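\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{thmm}{Theorem}
\renewcommand{\thethmm}{\Alph{thmm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\RR{{\mathbb R}}
\def\EE{{\mathbb E}}
\def\PP{{\mathbb P}}
\def\e{\epsilon}
\def\c{\gamma}
\def\G{\mathcal G}
\def\cP{\mathcal P}
\def\cR{\mathcal R}
\def\cS{\mathcal S}
\def\cO{\mathcal O}

\title[Poisson statistics for closed geodesics]{Poisson statistics for closed geodesics, and counting in the shortest intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how the lengths of closed geodesics are distributed at the scale of their mean spacing, which is exponentially small. For almost every smooth metric in any conformal class on a closed manifold with non-elementary hyperbolic fundamental group, the minimal lengths of the primitive free-homotopy classes obey Poisson statistics. The same holds for random perturbations within the class of rank one manifolds without focal points. For almost every negatively curved metric on a surface, we also show that Margulis's asymptotic formula holds in every interval $(t,t+e^{-(h-\e)t}]$, where $h$ is the entropy. This exponent is optimal. The result extends to every dimension, given any exponential error term in the prime geodesic theorem.
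\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a closed Riemannian manifold. The length of a free-homotopy class is the length of its shortest closed geodesic. Throughout, a \emph{class} is a primitive free-homotopy class, identified with its reverse. List the lengths of the classes as $\ell_1\le \ell_2\le\cdots$, and put $\pi(t)=\#\{n:\ell_n\le t\}$. In negative curvature, Margulis \cite{Mar} proved that
\begin{equation}\label{e:mar}
\pi(t)\sim \frac{e^{ht}}{2ht},
\end{equation}
where $h$ is the topological entropy of the geodesic flow and the factor $2$ accounts for orientation. Following Knieper \cite{Kn1,Kn2}, this was extended to rank one nonpositive curvature by Ricks \cite{Ri}, to surfaces without conjugate points by Climenhaga, Knieper and War \cite{CKW}, and to rank one manifolds without focal points by Wu \cite{Wu}.

Formula \eqref{e:mar} counts lengths in intervals of fixed size, whereas the mean spacing near $t$ is $2te^{-ht}$. Two questions arise. How short can the intervals be? And how are the lengths distributed at the scale of the mean spacing? The heuristic of quantum chaos is that for a typical metric they behave like independent random points, that is, like a Poisson process.

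On the first question, the known results come from estimates of the form
\begin{equation}\tag{E}\label{E}
\pi(t)=\tfrac12\operatorname{li}(e^{ht})+O(e^{(h-\delta)t})\quad\text{for some }\delta>0.
\end{equation}
Pollicott and Sharp \cite{PS1} proved \eqref{E} for negatively curved surfaces. In higher dimensions it was obtained under pinching assumptions in \cite{GLP}, and for all closed negatively curved manifolds in a preprint of Stoyanov \cite{St}. Such estimates reach intervals of length about $e^{-\delta t}$ with a small $\delta$; see also \cite{PeSt}.

On the second question, Pollicott and Sharp \cite{PS2} computed pair correlations for geodesics ordered by word length, at scales far above the mean spacing. Dolgopyat and Jakobson \cite{DJ} and Schenck \cite{Sc} studied the smallest gaps. The Poisson law of Mirzakhani and Petri \cite{MP} concerns a different limit, with bounded length and growing genus. To our knowledge, no closed manifold was known to have a Poisson length spectrum.

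In this paper, we answer both questions for almost every metric. Some exceptional metrics must be excluded. On an arithmetic surface whose group has integer traces, distinct lengths near $t$ are at least of order $e^{-t/2}$ apart, although $h=1$.

\subsection{Statement of main results}
Fix a closed connected $C^\infty$ Riemannian manifold $(M,g_0)$ of dimension at least two, with distance $d$, and a nonempty open set $U\subset M$. Let $\chi:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$. For each $j$, choose a maximal $2^{-j}$-separated set $Z_j\subset U$. We treat the $Z_j$ as disjoint index sets. For $p\in Z_j$, the \emph{bump of level $j$} at $p$ is $\psi_p=\chi(2^jd(\cdot,p))$. Set
\[
g_\omega=(1+\phi_\omega)^2g_0,\qquad \phi_\omega=\sum_{j\ge j_0}e^{-j^2}\sum_{p\in Z_j}\omega_p\psi_p .
\]
The $\omega_p$ are independent random variables with a common $C^1$ density on $\RR$, supported in $[-1,1]$.

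Let $\G$ be the set of metrics obtained by allowing all $|\omega_p|\le2$. The integer $j_0$ is arbitrary, provided the bumps are smooth and $|\phi_\omega|\le\frac12$ throughout $\G$. The set $\G$ is compact in the $C^\infty$ topology and shrinks to $g_0$ as $j_0\to\infty$. Below, $\ell_n$, $\pi$ and $h$ refer to $g_\omega$.

\begin{thmm}\label{A}
For almost every $\omega$, the following holds whenever
\begin{enumerate}
\item[(a)] $\pi_1(M)$ is non-elementary Gromov hyperbolic and $U=M$, or
\item[(b)] $g_\omega$ has rank one and no focal points.
\end{enumerate}
For every $K\ge2$, the distribution of
\[
\Big(\frac{\ell_{n+1}-\ell_n}{\ell_{n+K}-\ell_n},\ \dots,\ \frac{\ell_{n+K}-\ell_{n+K-1}}{\ell_{n+K}-\ell_n}\Big),
\]
with $n$ uniform in $\{1,\dots,N\}$, converges as $N\to\infty$ to the uniform distribution on the standard simplex.
\end{thmm}

The limit is the law of the proportions of $K$ consecutive gaps of a Poisson process, whatever its intensity. For example, the indices with $\ell_{n+2}-\ell_{n+1}>x(\ell_{n+1}-\ell_n)$ have density $1/(1+x)$. Gap ratios were introduced as a test for Poisson statistics in \cite{OH}.

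Case (a) makes no assumption on $g_0$, so metrics with Poisson length spectrum are $C^\infty$-dense in every conformal class on such a manifold. Case (b) holds for every $\omega$ if $g_0$ has nonpositive curvature, the curvature is negative on $\overline U$, and $j_0$ is large. This covers every nonpositively curved manifold having a point of negative curvature.

For the next two results, suppose that $U=M$ and that all metrics in $\G$ are negatively curved. This is so if $g_0$ is negatively curved and $j_0$ is large.

\begin{thmm}\label{B}
For almost every $\omega$ such that $g_\omega$ satisfies \eqref{E}, and for every $\e>0$,
\[
\pi(t+\Delta)-\pi(t)\sim\frac{e^{ht}}{2ht}\,(e^{h\Delta}-1)\qquad(t\to\infty),
\]
uniformly for $e^{-(h-\e)t}\le\Delta\le1$.
\end{thmm}

The exponent is optimal, since most intervals of length $e^{-(h+\e)t}$ near $t$ are empty.

\begin{thmm}\label{C}
For almost every $\omega$ such that $g_\omega$ satisfies \eqref{E}, and for every $K\ge1$, the distribution of
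\[
\frac{e^{h\ell_n}}{2\ell_n}\,(\ell_{n+1}-\ell_n,\dots,\ell_{n+K}-\ell_{n+K-1}),
\]
with $n$ uniform in $\{1,\dots,N\}$, converges as $N\to\infty$ to that of $K$ independent exponential variables of mean $1$.
\end{thmm}

By \cite{PS1}, the condition \eqref{E} is automatic for surfaces. By the preprint \cite{St}, it is automatic in all dimensions. Theorem \ref{A} does not use it.

The idea of changing one length by a bump that other geodesics avoid goes back to the bumpy metric theorem \cite{Ab}, and was made quantitative in \cite{Sc}. The difficulty here is that exponentially many geodesics must be handled with subexponentially many bumps. Moreover, in Theorem \ref{A} a shortest geodesic need not be unique or depend continuously on the metric. We overcome the first problem by counting geodesics that shadow one another; the near self-returns which appear are the encounters of \cite{SR}. We overcome the second by using the concavity of length in $\omega$. The overall scheme, a two-point estimate followed by a Poisson limit, is analogous to Minami's for the Anderson model \cite{Mi}.

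Section 2 contains background. Sections 3--5 prove Theorem \ref{A}, and Section 6 proves Theorems \ref{B} and \ref{C}.

\section{Geometric and probabilistic background}

\subsection{Growth of the fundamental group}
Join each point of $M$ to a base point by a path of bounded length. Every path $c$ then \emph{represents} an element $[c]\in\Gamma=\pi_1(M)$, and concatenation of paths corresponds to multiplication. Fix $\iota\in(0,1)$ much smaller than the injectivity radii of the metrics in $\G$. We say that $c'$ \emph{shadows} $c$ if the two paths stay within distance $\iota$ of each other. There is a finite set $E\subset\Gamma$ such that this implies $[c']\in E[c]E$.

Let $B_g(R)$ be the set of elements represented by paths of $g$-length at most $R$. Its exponential growth rate $h(g)$ is the volume entropy. In the absence of conjugate points it equals the topological entropy \cite{FM}. Fix nonempty open sets $U_0,U_1$ with $\overline U_0\subset U_1$ and $\overline U_1\subset U$. If $U=M$, take both equal to $M$.

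\begin{definition}
A metric $g$ is \emph{admissible} if $h=h(g)>0$ and there are $A>0$ and $h'<h$ such that, for large $R$,
\begin{enumerate}
\item[(G1)] $\#B_g(R)\le R^Ae^{hR}$;
\item[(G2)] $\pi_g(R)\ge R^{-A}e^{hR}$;
\item[(G3)] the geodesic segments of length $R$ that avoid $U_0$ represent at most $e^{h'R}$ elements.
\end{enumerate}
\end{definition}

\begin{lemma}\label{adm}
In cases (a) and (b) of Theorem \ref{A}, $g_\omega$ is admissible.
\end{lemma}
\begin{proof}
In case (a), $\#B_g(R)\le Ce^{hR}$ with $h>0$ by Coornaert \cite{Co}, and $\pi(R)\ge e^{hR}/(CR)$ for large $R$ by Coornaert and Knieper \cite{CK}. Condition (G3) is vacuous.

In case (b), $h>0$ and balls in the universal cover have volume at most $Ce^{hR}$ \cite{LWW}. This gives (G1). By \cite[Theorem A]{Wu}, the number of free-homotopy classes of length at most $R$ is asymptotic to $e^{hR}/(hR)$. Only $O(Re^{hR/2})$ of them are proper powers, so (G2) holds.

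Suppose (G3) fails. Then along a sequence $R\to\infty$ there are $(R,\iota)$-separated sets of size at least $e^{(h-o(1))R}$ whose orbit segments avoid $U_0$. By the standard proof of the variational principle \cite[Proposition 4.3.12]{FH}, a limit of their empirical measures has entropy $h$. This limit gives no mass to the vectors based in $U_0$. That is impossible, since the measure of maximal entropy is unique and fully supported \cite{LWW,CKP}.
\end{proof}

We will prove the conclusion of Theorem \ref{A} for almost every $\omega$ such that $g_\omega$ is admissible.

\subsection{Freezing all levels but one}
We also write $d$ for the Sasaki distance of $g_0$. Choose $\Lambda\ge1$ such that any two unit speed geodesics $c,c'$ of one metric in $\G$ satisfy
\begin{equation}\label{e:gron}
d(\dot c(s),\dot c'(s))\le e^{\Lambda(|s|+1)}d(\dot c(0),\dot c'(0)).
\end{equation}
For a large integer $T$, put
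\[
L=T^{1/3},\qquad \Theta=\exp(T^{3/4}),\qquad \nu=\exp(T^{4/5}),\qquad r=e^{-10\Lambda L}.
\]
Let $j$ be the least integer with $\rho:=2^{-j}\le e^{-13\Lambda L}$, and put $a=e^{-j^2}$. The quantities $\#Z_j$, $1/\rho$, $1/a$ and $T^{O(T^{2/3})}$ are all $\Theta^{o(1)}$, and $\Theta=\nu^{o(1)}$.

We condition on the coefficients of all levels other than $j$. Let $\G_T\subset\G$ be the family obtained by varying the level $j$ coefficients in $[-2,2]$. Let $g_*$ be the member for which they vanish, and put $h_*=h(g_*)$. For an integer $A$, let $\cR_T(A)$ be the following event, which depends only on the frozen coefficients.
\begin{enumerate}
\item[(R1)] $1/A\le h_*\le A$, and $\#\bigcup_{g\in\G_T}B_g(R)\le T^Ae^{h_*R}$ for $0\le R\le 2T$.
\item[(R2)] $\pi_{g_*}(T-2)\ge T^{-A}e^{h_*T}$.
\item[(R3)] For each $g\in\G_T$, the geodesic segments of length $L$ that avoid $U_1$ represent at most $e^{(h_*-1/A)L}$ elements.
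\end{enumerate}

\begin{lemma}\label{reg}
If $g_\omega$ is admissible, then there is $A$ such that $\cR_T(A)$ holds for all large $T$. Moreover, $T|h(g_\omega)-h_*|\to0$.
\end{lemma}
\begin{proof}
The metrics in $\G_T$ are $(1+O(a))$-bi-Lipschitz to $g_\omega$, and $aT\to0$. This gives the last assertion, (R1) and (R2). They are also $O(a\rho^{-2})$-close to $g_\omega$ in $C^2$, and $a\rho^{-2}e^{O(L)}\to0$. So each of their geodesic segments of length $L$ is $o(1)$-close to a $g_\omega$-geodesic segment of length $L$. Hence (G3) gives (R3).
\end{proof}

\emph{Conventions.} From now on we fix $A$ and work on $\cR_T(A)$, with $T$ large. The letter $\omega$ denotes the vector of level $j$ coefficients, and $\PP$ and $\EE$ are conditional on the frozen ones. All estimates are uniform in the frozen coefficients.

Let $\cP$ be the set of classes whose $g_*$-length lies in $[T/2,T+1]$. By (R1), $\#\cP\le T^{A+1}e^{h_*T}$. Their lengths vary by $o(1)$ over $\G_T$.

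A random set is \emph{negligible} if its expected size is at most $e^{h_*T-\kappa L}$ for some constant $\kappa>0$. By Markov's inequality, its size is then at most $e^{h_*T-\kappa L/2}$, outside an event of probability $e^{-\kappa L/2}$. By (R2), this size is $o(T^{-B}\pi(T-1))$ for every $B$.

Applying (R1) to each path, after rounding its length up, gives:
\begin{equation}\label{e:words}
\parbox{0.82\textwidth}{the sequences of $O(T^{2/3})$ paths, each of length at most $2T$ and of total length at most $R$, represent at most $\Theta^{o(1)}e^{h_*R}$ sequences of elements.}
\end{equation}
Here lengths may be measured in any metric of $\G_T$.

\subsection{The length functions}
Write $\ell_\c(\omega)$ for the length of $\c\in\cP$. The length of a fixed curve is affine in $\omega$. Hence $\ell_\c$ is \emph{concave}, and $|\ell_\c(\omega)-\ell_\c(\omega')|\le CT\|\omega-\omega'\|_\infty$. At any point where $\ell_\c$ is differentiable, and for any shortest geodesic $c$ in $\c$,
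\begin{equation}\label{e:first}
\partial_p\ell_\c=a\int_c\psi_p\,ds_0,
\end{equation}
where $ds_0$ is the length element of $g_0$.

\begin{lemma}\label{resample}
Let $\|\xi\|_\infty\le1$ and $0<\eta\le\frac12$. The laws of $\omega$ and $\omega+\eta\xi$ are within $\Theta^{o(1)}\eta$ in total variation. Moreover,
\[
e_\c:=\ell_\c(\omega)+\eta\nabla\ell_\c(\omega)\cdot\xi-\ell_\c(\omega+\eta\xi)
\]
satisfies $e_\c\ge0$ and $\EE e_\c\le\Theta^{o(1)}\eta^2$.
\end{lemma}
\begin{proof}
The product density $Q$ of $\omega$ satisfies $\|Q(\cdot+\eta\xi)-Q\|_{L^1}\le C\eta\,\#Z_j$. This is the first claim. Concavity gives $e_\c\ge0$, for $\xi$ and for $-\xi$. Adding the two quantities, we get
\begin{align*}
\EE e_\c&\le\EE\big[2\ell_\c(\omega)-\ell_\c(\omega+\eta\xi)-\ell_\c(\omega-\eta\xi)\big]\\
&=\int\big(\ell_\c(\omega+\eta\xi)-\ell_\c(\omega)\big)\big(Q(\omega+\eta\xi)-Q(\omega)\big)\,d\omega\le CT\eta^2\#Z_j.\qedhere
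\end{align*}
\end{proof}

\section{Shadowing and private bumps}

In this section, geodesics that are compared with each other belong to the same metric of $\G_T$. A time $s$ of a closed geodesic $c$ is \emph{close} to a family $\cS$ of closed geodesics if $d(\dot c(s),\pm\dot c'(s'))\le r$ for some $c'\in\cS$, some $s'$ and some sign. By \eqref{e:gron}, $c$ then shadows $c'$ or its reverse on $[s-4L,s+4L]$.

\subsection{Private bumps}

\begin{lemma}\label{private}
Suppose that every arc of $c$ of length $L$ meets $U_1$, and that $\cS$ has total length at most $T^2$. If some time of $c$ is not close to $\cS$, then there are a point $x$ of $c$ and $p\in Z_j$ such that $\psi_p=1$ on the $\rho$-ball about $x$, and $\operatorname{supp}\psi_p$ is at distance at least $\rho$ from $\cS$.
\end{lemma}
\begin{proof}
Within time $L+1$ of the given time, $c$ has an arc $\alpha\subset U$ of some fixed small length. By \eqref{e:gron}, the tangent vectors of $\alpha$ are at distance at least $r_0=re^{-\Lambda(L+2)}$ from those of $\cS$, with either orientation.

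Cut $\cS$ into $O(T^2)$ arcs of length at most $\iota$. Suppose two points of $\alpha$, a time $\tau$ apart, are both within $5\rho$ of one such arc. Then the two geodesics have tangent vectors within $C\rho/\tau$ of each other, up to sign. Hence $\tau\le C\rho/r_0$. The points of $\alpha$ within $5\rho$ of $\cS$ therefore have total length $O(T^2\rho/r_0)=o(1)$.

Choose $x\in\alpha$ outside this set, and $p\in Z_j$ within $\rho$ of $x$.
\end{proof}

We call $\psi_p$ a \emph{private bump} of $c$ relative to $\cS$.

\subsection{Good geodesics}

\begin{definition}
A closed geodesic $c$ is \emph{good} if
\begin{enumerate}
\item every arc of length $L$ meets $U_1$;
\item $d(\dot c(s),\pm\dot c(s'))>e^{-9\Lambda L}$ whenever $s$ and $s'$ are at least $\iota$ apart on the parameter circle.
\end{enumerate}
A class is good at $\omega$ if all its shortest geodesics are good.
\end{definition}

\begin{lemma}\label{good}
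For every $\omega$, at most $e^{h_*T-\kappa L}$ classes in $\cP$ are not good, where $\kappa>0$ is a constant.
\end{lemma}
\begin{proof}
If (1) fails, cut $c$ into an arc of length $L$ avoiding $U_1$ and its complement. By (R3) and (R1), there are at most $T^{O(1)}e^{h_*T-L/A}$ such classes.

Suppose (2) fails at times $s$ and $s+u$, where $u$ lies between $\iota$ and half the length of $c$. We claim that $c$ has two arcs of length $L$, with disjoint interiors, one of which shadows the other or its reverse.

If the sign is negative, then $u>4L$. Otherwise \eqref{e:gron} would put $\dot c(s+u/2)$ within $o(1)$ of its own negative. We may then take $[s,s+L]$ and $[s+u-L,s+u]$.

If the sign is positive and $u\ge L$, take $[s,s+L]$ and $[s+u,s+u+L]$. If it is positive and $u<L$, put $m=\lceil L/u\rceil$. By \eqref{e:gron} and the triangle inequality,
\[
d(\dot c(s),\dot c(s+mu))\le me^{\Lambda(L+1)}e^{-9\Lambda L}.
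\]
So we may take $[s,s+L]$ and $[s+mu,s+mu+L]$. This proves the claim.

Up to boundedly many choices, the class is determined by the elements represented by the first arc and by the two complementary arcs. These three arcs have total length at most $T+2-L$. By (R1), there are at most $T^{O(1)}e^{h_*(T-L)}$ possibilities.
\end{proof}

\begin{lemma}\label{distinct}
Let $c$ and $c'$ be shortest geodesics in distinct classes of $\cP$. If $c'$ is good, then some time of $c$ is not close to $c'$.
\end{lemma}
\begin{proof}
Suppose every time is close, and let $\tilde c$ be a lift of $c$ to the universal cover. For each $s$, there is a lift of $c'$ or of its reverse whose tangent passes within $r$ of $\dot{\tilde c}(s)$. By (2), two such oriented lifts whose tangents come within $e^{-9\Lambda L}$ of each other coincide. So the lift is unique, and by \eqref{e:gron} it is locally constant in $s$. Hence it is constant.

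The deck transformation of $\tilde c$ therefore preserves this lift. Since the class of $c'$ is primitive, $c'$ is not an iterate, so this transformation is a power of the deck transformation of $c'$. Since the class of $c$ is also primitive, the two classes agree. This is a contradiction.
\end{proof}

\subsection{Overlapping pairs}
Let $\cO$ be the set of pairs $(\c,\c')\in\cP^2$ with the following property. For \emph{some} metric in $\G_T$, there are shortest geodesics $c\in\c$ and $c'\in\c'$ such that the times of $c$ close to $c'$ have measure at least $T^{9/10}$. The set $\cO$ does not depend on $\omega$.

\begin{lemma}\label{overlap}
We have $\#\cO\le\exp(2h_*T-\kappa T^{9/10})$ for a constant $\kappa>0$.
\end{lemma}
\begin{proof}
Cut $c'$ into $O(T^{2/3})$ pieces of length between $L$ and $2L$. Choose $m\ge T^{9/10}/(16L)$ close times of $c$ that are $8L$-separated. The $4L$-neighbourhood of each contains an arc which shadows a whole piece of $c'$ or its reverse.

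So $c$ consists of $m$ such arcs and $m$ further arcs, the latter of total length at most $T+2-mL$. Once the elements represented by the pieces of $c'$ are given, there are $O(T)$ possibilities for each shadowing arc. Apply \eqref{e:words} to the pieces of $c'$ together with the further arcs of $c$. This gives $\#\cO\le\Theta^{o(1)}\exp(2h_*T-h_*T^{9/10}/16)$.
\end{proof}

\section{Separating neighbouring classes}

The next estimate uses the full range of the level $j$ coefficients. It does not require any continuity of the shortest geodesics.

\begin{lemma}\label{pair}
For distinct $\c,\c'\in\cP$ and any $y>0$,
\[
\PP\big(\c\text{ and }\c'\text{ are good, and }|\ell_\c-\ell_{\c'}|\le y\big)\le\Theta^{o(1)}y.
\]
\end{lemma}
\begin{proof}
Put $f=\ell_\c-\ell_{\c'}$ and $b=a\rho$. By Lemmas \ref{distinct} and \ref{private} and by \eqref{e:first}, at almost every point of this event there is $p\in Z_j$ with $\partial_pf\ge b$.

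Fix $p$ and all coordinates except $\omega_p$. Then $f$ is a difference of two concave $CT$-Lipschitz functions of $\omega_p$, so $f'$ has total variation $O(T)$. Divide $[-1,1]$ into $O(T/b)$ intervals, in the interior of each of which $f'$ oscillates by at most $b/2$.

If $f'\ge b$ somewhere in the interior of such an interval, then $f'\ge b/2$ throughout it. The set where $|f|\le y$ then has measure at most $4y/b$ in that interval. Summing over the intervals and over $p$, we bound the probability by $C\,\#Z_j\,Tb^{-2}y$.
\end{proof}

We now fix two further scales:
\[
\sigma=\nu e^{-h_*T},\qquad\eta=\nu\sigma=\nu^2e^{-h_*T}.
\]
Two distinct good classes are \emph{neighbours} if their lengths at $\omega$ differ by at most $T^2\eta$. A good class $\c$ is \emph{fine} if it has at most $\Theta\nu^2$ neighbours, and no neighbour $\c'$ with $(\c,\c')\in\cO$.

\begin{proposition}\label{fine}
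The set of classes in $\cP$ that are not fine is negligible. Moreover, fix $m$, and let $\c_1,\dots,\c_m$ be fine classes which are pairwise neighbours. Then, for almost every such $\omega$, there are $p_1,\dots,p_m\in Z_j$ with
\[
\partial_{p_i}\ell_{\c_i}\ge a\rho,\qquad\partial_{p_i}\ell_{\c_{i'}}=0\quad(i'\ne i).
\]
\end{proposition}
\begin{proof}
The classes that are not good form a negligible set, by Lemma \ref{good}.

By Lemma \ref{pair}, the expected number of pairs of neighbours is at most $\Theta^{o(1)}e^{2h_*T}\eta=\Theta^{o(1)}\nu^2e^{h_*T}$. So the expected number of classes with more than $\Theta\nu^2$ neighbours is at most $\Theta^{-1+o(1)}e^{h_*T}$.

By Lemmas \ref{overlap} and \ref{pair}, the expected number of pairs of neighbours in $\cO$ is at most $\Theta^{o(1)}\nu^2\exp(h_*T-\kappa T^{9/10})$. This proves the first claim.

For the second, choose shortest geodesics $c_i\in\c_i$. The times of $c_i$ close to one of the others have measure at most $mT^{9/10}$, which is less than the length of $c_i$. Now apply Lemma \ref{private} and \eqref{e:first}.
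\end{proof}

\section{Using resampling}

A \emph{window} is an interval $[i\sigma,(i+1)\sigma)$ with $i$ an integer. Let $\varrho_n$ be the number of lengths in the window containing $\ell_n$, divided by $\sigma$. This is the local density of the length spectrum.

\begin{proposition}\label{main}
Fix $K\ge1$, a compactly supported Lipschitz function $\Phi$ on $[0,\infty)^K$, and $\e>0$. For large $T$, with probability at least $1-T^{-2}$, every $N$ with $T-1<\ell_N\le T$ satisfies
\[
\Big|\frac1N\sum_{n\le N}\Phi\big(\varrho_n(\ell_{n+i}-\ell_{n+i-1})_{i=1}^K\big)-\int\Phi(x)e^{-x_1-\dots-x_K}dx\Big|\le\e.
\]
\end{proposition}

Let $\xi$ be an independent copy of $\omega$. By Lemma \ref{resample}, it suffices to prove the proposition for the lengths at $\omega+\eta\xi$, with failure probability $o(T^{-2})$. We first study the linearized lengths.

\subsection{The linear model}
Fix $\omega$ outside a null set. For each class $\c$ that is fine at $\omega$, put
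\[
Y_\c=\ell_\c(\omega)+\eta\nabla\ell_\c(\omega)\cdot\xi.
\]
In this subsection, expectations are over $\xi$.

Since $|Y_\c-\ell_\c(\omega)|\le CT\eta$, the fine classes for which $Y_\c$ can fall in a given window $W$ are pairwise neighbours. We call them the \emph{candidates} for $W$. There are at most $2\Theta\nu^2$ of them.

Take a bounded number of distinct candidates, and condition on all coordinates of $\xi$ except the $\xi_{p_i}$ given by Proposition \ref{fine}. We obtain:
\begin{equation}\label{e:dens}
\parbox{0.82\textwidth}{the $Y_{\c_i}$ are conditionally independent, and their densities are bounded by $\Theta^{o(1)}\eta^{-1}$ and have Lipschitz constants at most $\Theta^{o(1)}\eta^{-2}$.}
\end{equation}

Let $n_W$ be the number of $Y_\c$ in $W$. Since $\nu^2\sigma/\eta=\nu$, \eqref{e:dens} gives
\begin{equation}\label{e:nW}
\EE n_W^2\le\Theta^{2+o(1)}\nu^2.
\end{equation}

Fix bounded intervals $J_1,\dots,J_k\subset(0,\infty)$. For $\lambda\ge\nu/(2\Theta\sigma)$, define
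\[
H(y_0,\dots,y_k)=1_{W^{k+1}}(y)\prod_{i=1}^k1_{J_i}\big(\lambda(y_i-y_0)\big).
\]
Let $\bar H$ be the mean of $H$ over $W^{k+1}$. Then
\begin{equation}\label{e:Hbar}
\bar H=(1+o(1))(\lambda\sigma)^{-k}\prod_i|J_i|\le\Theta^{O(1)}\nu^{-k}.
\end{equation}
Let $S_W(\lambda)$ be the sum of $H(Y_{\c_0},\dots,Y_{\c_k})$ over all tuples of distinct candidates.

\begin{lemma}\label{variance}
We have
\[
\EE\big(S_W(\lambda)-\bar H\,n_W(n_W-1)\cdots(n_W-k)\big)^2\le\Theta^{O(1)}\nu.
\]
\end{lemma}
\begin{proof}
The difference is the sum of $G=H-\bar H1_{W^{k+1}}$ over tuples of distinct candidates. We have $\int G=0$ and $\int|G|\le2\bar H\sigma^{k+1}$. Expand the square as a sum over pairs of tuples.

Suppose first that the two tuples are disjoint. By \eqref{e:dens}, the joint density of the $2k+2$ variables differs on $W^{2k+2}$ from a constant by at most $\Theta^{o(1)}\sigma\eta^{-2k-3}$. The constant contributes zero. So these pairs contribute in total at most
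\[
\Theta^{O(1)}(\nu^2)^{2k+2}\,\bar H^2\sigma^{2k+2}\,\sigma\eta^{-2k-3}
=\Theta^{O(1)}\bar H^2\nu^{2k+1}\le\Theta^{O(1)}\nu.
\]

Now suppose the tuples involve $m\le2k+1$ distinct classes. For each pattern of coincidences, \eqref{e:dens} bounds the contribution by $\Theta^{O(1)}\nu^m$ times the mean over $W^m$ of $(H+\bar H)(H'+\bar H)$. Here $H'$ denotes $H$ evaluated on the second tuple.

The tuples share a variable, so $HH'$ vanishes unless all $m$ variables lie within $O(1/\lambda)$ of each other. Its mean is therefore at most $\Theta^{O(1)}\nu^{1-m}$. Each of the other three terms has mean $\bar H^2\le\Theta^{O(1)}\nu^{1-m}$. So this contribution is also at most $\Theta^{O(1)}\nu$.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{A}}

\begin{proof}[Proof of Proposition \ref{main}]
\emph{Step 1: finitely many tests.} Suppose the factorial moments of a sequence of point processes on $(0,\infty)$ converge to Lebesgue measure on all products $J_1\times\dots\times J_k$ of bounded intervals with rational endpoints. By the method of moments, the processes converge in distribution to the Poisson process of intensity $1$. Their first $K$ gaps, starting from $0$, then converge to independent exponential variables.

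Consequently there are finitely many tuples $(J_1,\dots,J_k)$ and a tolerance $\tau>0$ with the following property. If the corresponding factorial moments of a point process are within $\tau$ of $\prod|J_i|$, then the mean of $\Phi$ on its first $K$ gaps is within $\e/2$ of the required integral. (We set $\Phi=0$ when there are fewer than $K$ points.) Fix these tuples.

\emph{Step 2: regular windows.} Let $\lambda$ range over the $T^{O(1)}$ powers of $1+1/T$ in $[\nu/(2\Theta\sigma),\,2\Theta^3\nu/\sigma]$. Call a window \emph{regular} if $\nu/\Theta\le n_W\le\Theta^3\nu$ and the difference in Lemma \ref{variance} is at most $\nu^{3/4}$ in absolute value, for all these $\lambda$ and all the fixed tuples.

The points $Y_\c$ in the other windows form a negligible set. Indeed, there are $O(T/\sigma)$ relevant windows, and $\nu/\sigma=e^{h_*T}$. We consider the three ways in which a window can fail.
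\begin{itemize}
\item Windows with $n_W<\nu/\Theta$ contain $O(Te^{h_*T}/\Theta)$ points.
\item By \eqref{e:nW}, windows with $n_W>\Theta^3\nu$ contain at most $\Theta^{-1+o(1)}e^{h_*T}$ points in expectation.
\item By Lemma \ref{variance}, a given window fails the last condition with probability at most $\Theta^{O(1)}\nu^{-1/2}$. By \eqref{e:nW} and the Cauchy--Schwarz inequality, such windows contain at most $\Theta^{O(1)}\nu^{-1/4}e^{h_*T}$ points in expectation.
\end{itemize}

In a regular window, choose $\lambda=(1+O(1/T))n_W/\sigma$. By \eqref{e:Hbar},
\[
S_W(\lambda)/n_W=\prod_i|J_i|+o(1).
\]
The left side is a factorial moment of the points of $W$, as seen from a uniformly chosen one of them and rescaled by $\lambda$. So, by Step 1, the mean of $\Phi$ on the rescaled gaps in $W$ is within $\e/2$ of the required integral.

A regular window contains at most $\Theta^3\nu=o(\pi(T-1))$ points. Hence the same estimate holds, with an additional error $o(1)$, for the mean over all $Y_\c\le t$, uniformly in $t\in[T-1,T]$. Here each point is rescaled by the value $n_W/\sigma$ of its own window.

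\emph{Step 3: the true lengths.} Put $y=e^{-3h_*T/2}$. Discard the following classes:
\begin{itemize}
\item those of $g_*$-length less than $T/2$;
\item those in $\cP$ that are not fine;
\item those with $e_\c>y$;
\item those with $Y_\c$ within $y$ of an endpoint of a window.
\end{itemize}
These four sets are negligible with respect to the joint law of $(\omega,\xi)$. This follows from (R1), Proposition \ref{fine}, Lemma \ref{resample} and \eqref{e:dens}, respectively.

For every remaining class in $\cP$, the numbers $\ell_\c(\omega+\eta\xi)$ and $Y_\c$ lie in the same window and differ by at most $y$. The same then holds for their increasing rearrangements. In a regular window $\lambda y=o(1)$, so this displacement changes $\Phi$ by $o(1)$.

Inserting or deleting one point affects $O(K)$ blocks of $K$ consecutive gaps. Among the windows below $T+\frac12$, consider those in which the number of true lengths and $n_W$ differ by a factor greater than $1+1/T$. They contain at most $O(T)$ times as many points as were discarded. Thus, outside an event of probability $o(T^{-2})$, the mean in the proposition differs by $o(1)$ from the mean in Step 2, uniformly in $N$.
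\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Apply Proposition \ref{main} and the Borel--Cantelli lemma for every $A$, every $K$, every rational $\e$, and every $\Phi$ in a countable dense family. Then use Lemma \ref{reg}. For almost every choice of all the coefficients such that $g_\omega$ is admissible, we obtain:
\begin{equation}\label{e:limit}
\parbox{0.82\textwidth}{the distribution of $\varrho_n(\ell_{n+i}-\ell_{n+i-1})_{i=1}^K$, for $n$ uniform in $\{1,\dots,N\}$, converges to that of $K$ independent exponential variables of mean $1$.}
\end{equation}
Here $\varrho_n$ is defined using $T=\lceil\ell_N\rceil$.

Dividing by the sum of the coordinates removes $\varrho_n$. It carries the limit law to the uniform distribution on the simplex. Lemma \ref{adm} completes the proof.
\end{proof}

\section{Short intervals and completion of the proof}

In this section $U=M$, and all metrics in $\G$ have curvature at most $-\kappa_0^2<0$. Each class contains a unique closed geodesic. It is nondegenerate, so $\ell_\c$ is smooth in $\omega$. We now treat all classes, good or not, and use the whole range of the private coefficients.

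\subsection{Private bumps in negative curvature}
Let $c_\c$ denote the $g_*$-geodesic in the class $\c$. Closeness will always refer to these geodesics.

\begin{lemma}\label{exact}
Let $\c\in\cP$, and let $\cS$ consist of the $g_*$-geodesics of a bounded number of classes in $\cP$. Suppose some time of $c_\c$ is not close to $\cS$. Then there is $p\in Z_j$ such that:
\begin{enumerate}
\item the lengths of the classes in $\cS$ do not depend on $\omega_p$;
\item conditionally on the other coordinates, $\ell_\c$ has a density whose supremum and Lipschitz constant are at most $\Theta^{o(1)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
A geodesic of a metric in $\G_T$ has geodesic curvature $O(a/\rho)$ with respect to $g_*$. Lift such a closed geodesic to the universal cover, and let $f$ be the $g_*$-distance to the corresponding $g_*$-axis. At a positive maximum of $f$ along the lift, the Hessian comparison theorem gives
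\[
0\ge f''\ge\kappa_0\tanh(\kappa_0f)-O(a/\rho).
\]
Hence $f=O(a/\rho)=o(\rho)$. The lift projects onto the whole axis. So, in every class and for every $\omega$, the closed geodesic is within Hausdorff distance $o(\rho)$ of the $g_*$-geodesic.

Take $p$ from Lemma \ref{private}. By \eqref{e:first}, claim (1) holds, and $\partial_p\ell_\c\ge a\rho/2$ for every $\omega$.

Put $u=a\psi_p/(1+\phi_\omega)$, and let $I$ be the index form on periodic normal fields along the closed geodesic. The second variation formula gives
\[
-\partial_p^2\ell_\c=\sup_V\Big(2\int\langle\nabla u,V\rangle-I(V,V)\Big)\le\kappa_0^{-2}\int|\nabla u|^2=O(T),
\]
because $I(V,V)\ge\kappa_0^2\int|V|^2$. Also $\partial_p^2\ell_\c\le0$ by concavity. Since $\omega_p$ has a compactly supported $C^1$ density, (2) follows by a change of variables.
\end{proof}

\begin{lemma}\label{covered}
Let $\cS$ be as above. The number of $\c\in\cP$ for which at least half of the times of $c_\c$ (by measure) are close to $\cS$ is at most $\Theta^{o(1)}e^{h_*T/2}$. The number for which all times are close to $\cS$ is at most $\Theta^{o(1)}$.
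\end{lemma}
\begin{proof}
Cut $c_\c$ into $O(T^{2/3})$ pieces of length between $L$ and $2L$. A piece containing a close time shadows an arc of $\cS$, so it represents one of $T^{O(1)}$ elements. The other pieces have total length at most $(T+1)/2$ in the first case, and there are none in the second. Apply \eqref{e:words}.
\end{proof}

\subsection{Moments of the counting function}
Let $N(I)$ be the number of lengths in the interval $I$. Given $s>0$, put
\[
\bar N(I)=\frac1s\int_0^sN(I+u)\,du.
\]

\begin{proposition}\label{moment}
Let $I\subset[T-2\sqrt T,T+\frac14]$ with $|I|\le s\le\frac14$, and suppose that $\mu:=|I|e^{h_*T}\ge1$. Then, for each fixed $k$,
\[
\EE\big(N(I)-\bar N(I)\big)^{2k}\le\Theta^{o(1)}\mu^{2k}\big(s+e^{-h_*T/2}+\mu^{-1}\big)^k.
\]
\end{proposition}
\begin{proof}
We have $N(I)-\bar N(I)=\sum_{\c\in\cP}F(\ell_\c)$, where $|F|\le1$, $\int F=0$, $\int|F|\le2|I|$, and $F$ is supported in an interval of length $2s$. So, in the situation of Lemma \ref{exact}, integration over $\omega_p$ alone gives
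\begin{equation}\label{e:two}
|\EE_pF(\ell_\c)|\le\Theta^{o(1)}|I|s,\qquad\EE_p|F(\ell_\c)|\le\Theta^{o(1)}|I|.
\end{equation}

Expand the moment as a sum over tuples $(\c_1,\dots,\c_{2k})$. Call the index $i$ \emph{isolated} if some time of $c_{\c_i}$ is not close to the geodesics of the other indices.

If $i$ is not isolated, then at least half of its times are close to earlier indices, or at least half are close to later ones. Reversing the tuple does not change its contribution. So, at the cost of a factor $2$, we may assume that the first alternative holds for at least half of the non-isolated indices.

We divide the non-isolated indices into three types:
\begin{enumerate}
\item[(i)] all times are close to earlier indices;
\item[(ii)] at least half of the times, but not all, are close to earlier indices;
\item[(iii)] the rest.
\end{enumerate}

First integrate over the private coefficients of the isolated indices. Each of these affects only its own factor. By \eqref{e:two}, each isolated index contributes at most $\Theta^{o(1)}|I|s$, whatever the other coefficients are.

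Next take absolute values in the remaining factors, and treat them from last to first. An index of type (i) contributes at most $1$. An index of type (ii) or (iii) has a private coefficient that does not affect the earlier factors. By \eqref{e:two}, it contributes at most $\Theta^{o(1)}|I|$.

Finally, fix the pattern of types and sum over the classes, choosing them from first to last. Use Lemma \ref{covered} for types (i) and (ii), and $\#\cP\le\Theta^{o(1)}e^{h_*T}$ otherwise. Up to a factor $\Theta^{o(1)}$, an index then contributes
\[
\mu s\ \text{ if isolated},\qquad1\ \text{ in (i)},\qquad\mu e^{-h_*T/2}\ \text{ in (ii)},\qquad\mu\ \text{ in (iii)}.
\]
At most $k$ indices are of type (iii), and the bound follows.
\end{proof}

\subsection{Proofs of Theorems \ref{B} and \ref{C}}
We take $s=e^{-\delta'T}$, and apply all probabilistic estimates for every $A$ and every rational $\delta'>0$. All metrics in $\G$ are admissible by Lemma \ref{adm}, so Lemma \ref{reg} applies.

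Suppose $g_\omega$ satisfies \eqref{E}, and choose $\delta'<\min(\delta,h/2)$. For $I=(t,t+\Delta]$ with $\Delta\le s$,
\[
\frac\Delta sN\big((t+\Delta,t+s]\big)\le\bar N(I)\le\frac\Delta sN\big((t,t+s+\Delta]\big).
\]
Hence, by \eqref{E}, whenever $\Delta=o(s)$,
\begin{equation}\label{e:mean}
\bar N(I)\sim\Delta\,\frac{e^{ht}}{2t},
\end{equation}
uniformly for $t\in[T-2\sqrt T,T]$. The same holds for half-open intervals of the other kind.

\begin{proof}[Proof of Theorem \ref{B}]
It suffices to treat rational $\e<h/2$. Cover $[T-1,T]$ by consecutive intervals $I$ of length $e^{-(h_*-\e/2)T}$, so that $\mu=e^{\e T/2}$. There are $O(e^{AT})$ of them. Put $\beta=\min(\delta',1/(2A),\e/2)$.

Whenever $|I|\le s$, Proposition \ref{moment} and Markov's inequality give
\[
\PP\big(|N(I)-\bar N(I)|>\mu e^{-\beta T/4}\big)\le\Theta^{o(1)}e^{-k\beta T/2}.
\]
Choose $k$ with $k\beta/2>A+1$, and apply the Borel--Cantelli lemma. Almost surely, for all large $T$ for which $\cR_T(A)$ holds, none of these events occurs.

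By \eqref{e:mean}, $\bar N(I)$ is of order $\mu/T$. Hence $N(I)\sim\int_Ie^{hu}(2u)^{-1}du$, uniformly over all these intervals.

An interval $(t,t+\Delta]$ with $e^{-(h-\e)t}\le\Delta\le1$ is a union of such intervals, up to boundedly many pieces of relative length $o(1)$. Therefore
\[
\pi(t+\Delta)-\pi(t)\sim\int_t^{t+\Delta}\frac{e^{hu}}{2u}\,du\sim\frac{e^{ht}}{2ht}(e^{h\Delta}-1).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
By \eqref{e:limit}, it suffices to show that $\varrho_n\sim e^{h\ell_n}/(2\ell_n)$ for all but $o(N)$ indices $n\le N$. Here $T=\lceil\ell_N\rceil$. By (R1) and (R2), the indices with $\ell_n<T-\sqrt T$ can be ignored.

Apply Proposition \ref{moment}, with $k=1$, to the windows $W$ that meet $[T-\sqrt T,T]$. Here $\mu=\nu$, so $\EE|N(W)-\bar N(W)|\le\Theta^{o(1)}\nu^{1/2}$. Summing over these windows,
\[
\EE\sum_W|N(W)-\bar N(W)|\le\Theta^{o(1)}\nu^{-1/2}e^{h_*T}.
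\]
The windows with $|N(W)-\bar N(W)|>\bar N(W)/T$ contain at most $T+1$ times this sum of lengths. These lengths therefore form a negligible set. By the Borel--Cantelli lemma, their number is almost surely $o(N)$.

In every other window, \eqref{e:mean} gives $\varrho_n=N(W)/\sigma\sim e^{h\ell_n}/(2\ell_n)$. This completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ab} R.~Abraham, \emph{Bumpy metrics}, Global Analysis, Proc. Sympos. Pure Math. 14, Amer. Math. Soc., 1970, 1--3.

\bibitem{CKP} D.~Chen, L.~Kao and K.~Park, \emph{Properties of equilibrium states for geodesic flows over manifolds without focal points}, Adv. Math. 380 (2021), 107564.

\bibitem{CKW} V.~Climenhaga, G.~Knieper and K.~War, \emph{Closed geodesics on surfaces without conjugate points}, arXiv:2008.02249.

\bibitem{Co} M.~Coornaert, \emph{Mesures de Patterson--Sullivan sur le bord d'un espace hyperbolique au sens de Gromov}, Pacific J. Math. 159 (1993), 241--270.

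\bibitem{CK} M.~Coornaert and G.~Knieper, \emph{Growth of conjugacy classes in Gromov hyperbolic groups}, Geom. Funct. Anal. 12 (2002), 464--478.

\bibitem{DJ} D.~Dolgopyat and D.~Jakobson, \emph{On small gaps in the length spectrum}, J. Mod. Dyn. 10 (2016), 339--352.

\bibitem{FH} T.~Fisher and B.~Hasselblatt, \emph{Hyperbolic flows}, European Mathematical Society, 2019.

\bibitem{FM} A.~Freire and R.~Ma\~n\'e, \emph{On the entropy of the geodesic flow in manifolds without conjugate points}, Invent. Math. 69 (1982), 375--392.

\bibitem{GLP} P.~Giulietti, C.~Liverani and M.~Pollicott, \emph{Anosov flows and dynamical zeta functions}, Ann. of Math. 178 (2013), 687--773; see also the authors' erratum.

\bibitem{Kn1} G.~Knieper, \emph{On the asymptotic geometry of nonpositively curved manifolds}, Geom. Funct. Anal. 7 (1997), 755--782.

\bibitem{Kn2} G.~Knieper, \emph{The uniqueness of the measure of maximal entropy for geodesic flows on rank 1 manifolds}, Ann. of Math. 148 (1998), 291--314.

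\bibitem{LWW} F.~Liu, F.~Wang and W.~Wu, \emph{On the Patterson--Sullivan measure for geodesic flows on rank 1 manifolds without focal points}, Discrete Contin. Dyn. Syst. 40 (2020), 1517--1554.

\bibitem{Mar} G.~A.~Margulis, \emph{On some aspects of the theory of Anosov systems}, Springer, 2004.

\bibitem{Mi} N.~Minami, \emph{Local fluctuation of the spectrum of a multidimensional Anderson tight binding model}, Comm. Math. Phys. 177 (1996), 709--725.

\bibitem{MP} M.~Mirzakhani and B.~Petri, \emph{Lengths of closed geodesics on random surfaces of large genus}, Comment. Math. Helv. 94 (2019), 869--889.

\bibitem{OH} V.~Oganesyan and D.~A.~Huse, \emph{Localization of interacting fermions at high temperature}, Phys. Rev. B 75 (2007), 155111.

\bibitem{PeSt} V.~Petkov and L.~Stoyanov, \emph{Distribution of periods of closed trajectories in exponentially shrinking intervals}, Comm. Math. Phys. 310 (2012), 675--704.

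\bibitem{PS1} M.~Pollicott and R.~Sharp, \emph{Exponential error terms for growth functions on negatively curved surfaces}, Amer. J. Math. 120 (1998), 1019--1042.

\bibitem{PS2} M.~Pollicott and R.~Sharp, \emph{Correlations for pairs of closed geodesics}, Invent. Math. 163 (2006), 1--24.

\bibitem{Ri} R.~Ricks, \emph{Counting closed geodesics in a compact rank one locally CAT(0) space}, arXiv:1903.07635.

\bibitem{Sc} E.~Schenck, \emph{Exponential gaps in the length spectrum}, J. Mod. Dyn. 16 (2020), 207--223.

\bibitem{SR} M.~Sieber and K.~Richter, \emph{Correlations between periodic orbits and their r\^ole in spectral statistics}, Phys. Scr. T90 (2001), 128--133.

\bibitem{St} L.~Stoyanov, \emph{Gibbs measures for contact Anosov flows are all exponentially mixing}, arXiv:2501.02537.

\bibitem{Wu} W.~Wu, \emph{Counting closed geodesics on rank one manifolds without focal points}, arXiv preprint, 2021.

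\end{thebibliography}
\end{document}
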